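\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mper}{\mathcal{M}_{\mathrm{per}}}
\newcommand{\oW}{\overline{W}}
\newcommand{\qc}{\mathrm{qc}}

\begin{document}

\title{Soft modes, non-periodic mechanisms, and the universality\\ of lattice metamaterials}
\author{Claude}
\date{Autonomous unpublished manuscript}
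\maketitle

\begin{abstract}
The soft modes of a periodic lattice of springs are the macroscopic deformations on which its effective energy vanishes. Li and Kohn identified them for some planar conformal metamaterials. We consider all lattices, in every dimension $d\ge2$. We show that the zero set of the effective energy is always the quasiconvex hull of the macroscopic gradients of mechanisms, provided that non-periodic mechanisms are counted. Conversely, every compact, frame-indifferent, quasiconvex set containing the identity is exactly the zero set for some lattice of hinged simplices, and this lattice can be chosen so that all its periodic mechanisms are macroscopically rigid. At small strains the construction needs no interpenetration and uses perturbations of a single lattice. We also show that the existence of a nontrivial soft mode is undecidable, and that a deformed Kagome lattice is either conformal or soft on an open set of gradients.
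\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper describes where the soft modes of a lattice metamaterial come from, and determines which families of soft modes can occur.
\medskip

\noindent{\sc Motivation.}
A structure made of stiff panels and hinges can often change its shape at almost no cost. The usual explanation has two steps: one finds a periodic mechanism, and then lets its parameter vary slowly in space \cite{CCHR,ZNCTP}. Li and Kohn \cite{LKa} proposed a definition that does not presuppose this picture. They call a deformation a soft mode if its homogenized energy vanishes. In \cite{LKb} they proved that the soft modes of the Kagome and Rotating Squares metamaterials are the compressive conformal maps.

Their work raises two general questions. Can a lattice have soft modes that do not come from modulating a mechanism? And how are soft modes to be found when the lattice is not conformal? Behind both lies a design question, studied by Milton \cite{Mila,Milb}: which sets of macroscopic deformations can a hinged structure be built to allow?
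\medskip

\noindent{\sc Mathematical context.}
Let $\cZ$ be the set of matrices at which the effective energy density vanishes. The general properties of $\cZ$ are those of the set of recoverable strains of a martensitic crystal \cite{Bha}: it is compact, frame-indifferent and quasiconvex. For a crystal, the set is the quasiconvex hull of known energy wells. For a lattice, the first difficulty is to say what plays the role of the wells.

There is also reason to expect $\cZ$ to be much more special than a general quasiconvex set. A lattice is specified by finitely many numbers, and its mechanisms of any given period are the solutions of finitely many polynomial equations and inequalities. We shall see that this expectation is wrong, because periodic mechanisms can miss everything that is soft about a lattice.
\medskip

\noindent{\sc Main ideas and results.}
Precise statements are in Section \ref{subsec:main}. Informally, we prove the following.
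\begin{enumerate}[(1)]
\item For every lattice, $\cZ$ is the quasiconvex hull of the macroscopic gradients of its energy-free deformations, periodic or not (Theorem \ref{thm:hull}).
\item Those gradients can form \emph{any} compact frame-indifferent set $K$ containing the identity, even if all periodic mechanisms are macroscopically rigid (Theorem \ref{thm:universal}). The lattice consists of non-overlapping simplices, so in the plane it is a cut-out of triangles like the Kagome lattice. Together with (1), this characterizes the possible sets $\cZ$ exactly (Corollary \ref{cor:class}).
\item If the strains in $K$ are small, the lattice is a small perturbation of one fixed lattice. The deformations then involve no interpenetration, and paths in $K$ are followed by continuous motions (Theorem \ref{thm:small}).
\item No algorithm decides whether a planar lattice has a soft mode other than a rigid motion (Theorem \ref{thm:undecidable}).
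\item Among deformed Kagome lattices, only the conformal ones have a lower-dimensional set $\cZ$. Each of the others also has a soft mode that no mixture of its one-periodic mechanisms achieves (Theorem \ref{thm:kagome}).
\end{enumerate}

The proof of (1) views a deformation of small energy from a randomly chosen cell. In the limit this gives a stationary random mechanism, to which the ergodic theorem applies.

The proof of (2) has two parts. We first show that any semialgebraic rule relating the states of neighboring cells is obeyed by the mechanisms of some cut-out lattice. We then find one rule that recognizes an arbitrary compact set. The complement of $K$ is a countable union of balls, and we store the list of these balls in the binary digits of finitely many lengths. Each row of cells reads part of the list, checks that the macroscopic gradient avoids the balls it has read, and starts again. An irrational rotation decides how far each row reads. It ensures that every ball is checked somewhere, and it also prevents periodicity.

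These results have limits. The lattices in (2) and (3) are very complicated and very sensitive to their dimensions, so they are not practical designs. At large strains we permit interpenetration, as \cite{LKb} does, and we do not know whether (3) extends to that regime. In (5) we do not determine $\cZ$ exactly.
\medskip

\noindent{\sc Related literature.}
\begin{itemize}
\item Soft modes obtained by modulating a periodic mechanism are studied in \cite{CCHR,ZNCTP}, and a continuum version of the Rotating Squares system is homogenized in \cite{DEK}. For periodic mechanisms see \cite{BS,LK23}, and for deformed Kagome lattices see \cite{RZSM}.

\item The closest precedent for (2) is due to Milton \cite{Mila}. He showed that any continuous curve of nondegenerate strains is approximately realized by a periodic structure of bars and pivots, in two and three dimensions. In \cite{Milb} he constructed planar materials with two macroscopic degrees of freedom. Our realization is exact, applies to arbitrary compact sets, and controls all deformations of small average energy. The corresponding problem in linear elasticity is treated in \cite{MC,CS}.

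\item That \emph{finite} linkages trace all compact semialgebraic sets goes back to Kempe \cite{Kem} and was proved in \cite{KM,Kin}. A noncrossing planar version is in \cite{Abel}, and infinite non-periodic linkages are considered in \cite{OP}. Lemma \ref{lem:semialg} is a variant of these theorems, and it uses their classical tools, notably Peaucellier's inversor. Our coupler is the braced parallelogram of \cite{KM}.

\item Using local rules to force ever longer computations is an idea from tiling theory and symbolic dynamics \cite{Ber,Rob,Hoc}. Reading the digits of a real number with a piecewise affine map is familiar from analog computation \cite{Moo}.
\end{itemize}

\section{Problem setup and main results}\label{sec:setup}

\subsection{Lattices of springs and cut-out lattices}

Fix $d\ge2$ and a basis $v_1,\dots,v_d$ of $\R^d$. Let $\Lambda$ be the group it generates, and let $U=\{\sum t_iv_i: 0\le t_i<1\}$ be the unit cell.

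\begin{definition}
A \emph{lattice} consists of a set of nodes in $\R^d$ containing $0$, a set of springs (pairs of distinct nodes), and a set of penalized simplices (nondegenerate $d$-simplices whose edges are springs). Each of these sets is $\Lambda$-invariant and finite modulo $\Lambda$, and any two nodes are joined by a path of springs.

It is a \emph{cut-out lattice} if the penalized simplices and their faces form a simplicial complex, and every spring is an edge of this complex.
\end{definition}

The Kagome and Rotating Squares models of \cite{LKb} are cut-out lattices.

A deformation $u$ assigns a point of $\R^d$ to each node. We extend it affinely to each penalized simplex. The spring $xy$ has energy
\[
\kappa_{xy}\big(|u(x)-u(y)|-|x-y|\big)^2,
\]
where the constants $\kappa_{xy}>0$ are periodic. A penalized simplex $T$ has energy $|T|/\eta$ if $\det Du|_T\le0$, and energy $0$ otherwise; here $\eta>0$ is fixed. Choose representatives modulo $\Lambda$ of the springs and simplices, and let $E(u,\alpha)$ be the total energy of their translates by $\alpha\in\Lambda$.

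\subsection{The effective energy, soft modes and mechanisms}

We call a function \emph{$k$-periodic} if it is invariant under $k\Lambda$. The effective energy density is
\begin{equation}\label{eq:W}
\oW(F)=\inf_{k\ge1}\ \inf_{\psi\ k\text{-periodic}}\ \frac1{k^d|U|}\sum_{\alpha\in\Lambda\cap kU}E(Fx+\psi,\alpha).
\end{equation}
This is the formula shown in \cite{LKa} to give the $\Gamma$-limit of the scaled energies. We take it as our definition. The \emph{soft set} is
\[
\cZ=\{F:\oW(F)=0\},
\]
and a \emph{soft mode} is a map whose gradient lies in $\cZ$ almost everywhere. The set $\cZ$ does not depend on $\eta$ or on the $\kappa_{xy}$, since different choices give comparable energies.

A \emph{mechanism} is a deformation of the whole lattice with zero energy. It has \emph{macroscopic gradient} $F$ if $u(x)=Fx+o(|x|)$ as $|x|\to\infty$. It is \emph{periodic} if $u(x)-Fx$ is $k$-periodic for some $k$. We write $\cM$ for the set of macroscopic gradients of mechanisms, and $\Mper$ for the set of those of periodic mechanisms.

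A set $K$ of matrices is \emph{frame-indifferent} if $QK=K$ for all $Q\in SO(d)$. Angle brackets denote the mean of a periodic function. A continuous function $f:\R^{d\times d}\to\R$ is \emph{quasiconvex} if $f(F)\le\langle f(F+D\phi)\rangle$ for all $F$ and all periodic Lipschitz $\phi$; the choice of period cell does not matter. The \emph{quasiconvex hull} of a compact set $K$ is
\[
K^\qc=\{F: f(F)\le\max_K f\ \text{ for all quasiconvex } f\},
\]
and $K$ is \emph{quasiconvex} if $K^\qc=K$. We refer to \cite{Mul} for the following standard facts. Convex functions and $\pm\det$ are quasiconvex. So is every quadratic form that is nonnegative on rank-one matrices. If two points of $K$ differ by a rank-one matrix, the segment between them lies in $K^\qc$. Note that $SO(d)$ is quasiconvex, since it is described by $|F|^2\le d$ and $\det F\ge1$.

\subsection{Our main results}\label{subsec:main}

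\begin{theorem}\label{thm:hull}
For every lattice, the set $\cM$ is bounded and $\cZ=(\overline{\cM})^\qc$.
\end{theorem}

\begin{theorem}\label{thm:universal}
Let $K\subset\R^{d\times d}$ be compact and frame-indifferent, with $I\in K$. There is a cut-out lattice for which
\[
\cM=K\qquad\text{and}\qquad\Mper=SO(d).
\]
\end{theorem}

These theorems are proved in Sections \ref{sec:hull} and \ref{sec:rule}. Together they classify soft sets.

\begin{corollary}\label{cor:class}
For a set $K\subset\R^{d\times d}$, the following are equivalent:
\begin{enumerate}[(a)]
\item $K$ is the soft set of a lattice;
\item $K$ is the soft set of a cut-out lattice with $\Mper=SO(d)$;
\item $K$ is compact, frame-indifferent and quasiconvex, and contains $I$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (a). Theorem \ref{thm:hull} shows that $K$ is compact and quasiconvex, and the other properties in (c) are clear from \eqref{eq:W}. Assume (c). The lattice of Theorem \ref{thm:universal} has $\cZ=K^\qc=K$, which gives (b). Finally, (b) implies (a).
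\end{proof}

Mixing rotations produces only rotations. So if $K\ne SO(d)$, the nontrivial soft modes in (b) cannot be obtained by modulating or mixing periodic mechanisms. For example, there is a planar cut-out with exactly the soft modes of the Kagome lattice in which no periodic mechanism produces any macroscopic strain.

Our next result shows that this phenomenon is not caused by interpenetration. We call a deformation of a cut-out lattice \emph{injective} if it is one-to-one on the union of the simplices.

\begin{theorem}\label{thm:small}
For each $d\ge2$ there are a cut-out lattice $\mathcal U$ and a number $\varepsilon_0>0$ with the following property. Let $K$ be as in Theorem \ref{thm:universal}, and suppose that all its points are within distance $\varepsilon\le\varepsilon_0$ of $SO(d)$, where $\varepsilon>0$. Then a periodic displacement of the nodes of $\mathcal U$, whose size tends to $0$ with $\varepsilon$, yields a cut-out lattice such that:
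\begin{enumerate}[(a)]
\item $\cM=K$ and $\Mper=SO(d)$;
\item every $F\in K$ is the macroscopic gradient of an injective mechanism;
\item if $F(t)$, $0\le t\le1$, is a continuous path in $K$ with $F(0)=I$, then there is a continuous family of injective mechanisms $u_t$, $-1\le t\le1$, with $u_{-1}(x)=x$, whose macroscopic gradient is $I$ for $t\le0$ and $F(t)$ for $t\ge0$.
\end{enumerate}
\end{theorem}

Continuity in (c) means that each node moves continuously. Taking $K=\{cQ: 1-r\le c\le1,\ Q\in SO(d)\}$ with $r$ small, we obtain a periodic structure that contracts through a continuous, collision-free motion, although none of its periodic mechanisms changes its size.

\begin{theorem}\label{thm:undecidable}
There is no algorithm which, given a planar cut-out lattice with real algebraic coordinates, decides whether $\cZ=SO(2)$.
\end{theorem}

Thus no general procedure can do for all lattices what \cite{LKb} does for the conformal examples. Theorem \ref{thm:hull} is nevertheless useful for particular lattices, as our last result shows.

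Identify $\R^2$ with $\C$. Let $(a_1,a_2)$, $(b_1,b_2)$ and $(v_1,v_2)$ be positively oriented bases with $v_i=a_i+b_i$. A \emph{deformed Kagome lattice} is a cut-out lattice made of the $\Lambda$-translates of the triangles
\[
T=(0,a_1,a_2),\qquad T'=(0,-b_1,-b_2).
\]
Define real-linear maps $A$ and $B$ by $Av_i=a_i$ and $Bv_i=b_i$. Rotating all copies of $T$ by a unit complex number $p$, and all copies of $T'$ by another one $q$, gives a one-periodic mechanism. The gradients of these mechanisms form the set
\[
\cM_1=\{pA+qB:|p|=|q|=1\}.
\]
Let $\lambda_1\le\lambda_2$ be the singular values of $BA^{-1}$. They are equal exactly when the linear map taking $T$ to $T'$ is a similarity.

\begin{theorem}\label{thm:kagome}
Consider a deformed Kagome lattice.
\begin{enumerate}[(a)]
\item If $\lambda_1=\lambda_2$, every matrix in $\cZ$ is conformal.
\item If $\lambda_1<\lambda_2$, every matrix can be written uniquely as $pA+qB$ with $p,q\in\C$, and
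\begin{equation}\label{eq:lens}
\cM_1^\qc=\big\{pA+qB:\ \lambda_1^2(1-|q|^2)\le1-|p|^2\le\lambda_2^2(1-|q|^2)\big\}.
\end{equation}
In particular, $\cZ$ has nonempty interior in $\R^{2\times2}$.
\item If $\lambda_1<\lambda_2$, then $B\in\cZ\setminus\cM_1^\qc$. If moreover some angle of $T$ is an irrational multiple of $\pi$, then $B\notin\Mper$.
\end{enumerate}
\end{theorem}

Part (a) is essentially contained in \cite[Section 5]{LKb}. We include it to complete the dichotomy.

\section{An ergodic argument: soft modes are mixtures of mechanisms}\label{sec:hull}

This section proves Theorem \ref{thm:hull}. We often use the fact that $E(u,\alpha)$ is bounded whenever the deformed lengths of the springs are bounded.

Fix a periodic triangulation of $\R^d$ with vertex set $\Lambda$. For a deformation $u$, let $\hat u$ be the piecewise affine interpolant of $u|_\Lambda$. The lattice is connected, so there is a constant $L$ such that every mechanism satisfies $|D\hat u|\le L$. Hence $\cM$ is bounded.

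\subsection{Mixtures of mechanisms are soft}

\begin{lemma}\label{lem:qc}
The function $\oW$ is quasiconvex, and it vanishes on $\cM$.
\end{lemma}

\begin{proof}
Let $\phi$ be $1$-periodic and piecewise affine, with $F+D\phi=F_i$ on simplices $S_i$ that partition $U$. Choose $\psi_i$ nearly optimal in \eqref{eq:W} for $F_i$. For large $k$, set $\psi(x)=k\phi(x/k)+\psi_i(x)$ at the nodes in $kS_i$, and extend $\psi$ to be $k$-periodic. Inside $kS_i$, the cell energies of $Fx+\psi$ equal those of $F_ix+\psi_i$. The exceptions are $O(k^{d-1})$ cells near the boundaries, and their energies are bounded independently of $k$. Letting $k\to\infty$ gives
\[
\oW(F)\le\langle\oW(F+D\phi)\rangle .
\]
Sawtooth functions $\phi$ show that $\oW$ is convex in each direction $a\otimes v_i^*$, where $(v_i^*)$ is the dual basis. So $\oW$ is separately convex and finite, hence continuous. The inequality now extends to Lipschitz $\phi$ by approximation.

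Next let $u$ be a mechanism with macroscopic gradient $F$, and fix a small $\theta>0$. Let $\chi$ be a cutoff function on $kU$ that vanishes within distance $\theta k$ of the boundary, equals $1$ at distance more than $2\theta k$, and has $|D\chi|\le C/(\theta k)$. Extend $\psi=\chi(u-Fx)$ to be $k$-periodic. Since $u-Fx=o(k)$ on $kU$, the deformed spring lengths of $Fx+\psi$ are at most $C$ for large $k$, with $C$ independent of $\theta$. The energy vanishes outside a fraction $C\theta$ of the cells. Thus $\oW(F)\le C\theta$, and $\theta$ was arbitrary.
\end{proof}

It follows that $(\overline\cM)^\qc\subset\cZ$.

\subsection{Soft modes are mixtures of mechanisms}

We need the following form of Zhang's lemma \cite{Zha}. Its proof is recalled in Appendix \ref{app}.

\begin{lemma}\label{lem:zhang}
Let $\phi_j$ be Lipschitz and $k_j$-periodic, with $\langle|D\phi_j|^2\rangle$ bounded. Suppose that the distributions of $F+D\phi_j$ over a period cell converge weakly to a compactly supported probability measure $\nu$. Then $f(F)\le\int f\,d\nu$ for every quasiconvex $f$.
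\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
It remains to show that $F\in\cZ$ implies $F\in(\overline\cM)^\qc$. Choose $u_j=Fx+\psi_j$, with $\psi_j$ $k_j$-periodic, whose average energy tends to $0$.

\emph{Step 1: a stationary random mechanism.}
Give the space of deformations with $u(0)=0$ the product topology. The group $\Lambda$ acts on it by the shifts $u\mapsto u(\cdot+\alpha)-u(\alpha)$. Let $\mu_j$ be the distribution of the shift of $u_j$ by a uniformly random $\alpha\in\Lambda\cap k_jU$. This measure is shift-invariant, and the expected energy of every spring and simplex tends to $0$. Each node $x$ is joined to $0$ by a path of springs, so
\begin{equation}\label{eq:moment}
\sup_j\int|u(x)|^2\,d\mu_j<\infty .
\end{equation}
The measures are therefore tight, and a subsequence converges weakly to a shift-invariant probability measure $\mu$.

The energy of a spring is continuous and nonnegative, so it vanishes $\mu$-almost surely. The event $\det Du|_T<0$ is open, so it has $\mu$-probability $0$. A simplex whose edge lengths are preserved has $\det Du|_T=\pm1$. Thus $\mu$-almost every $u$ is a mechanism.

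\emph{Step 2: its macroscopic gradient.}
Apply the pointwise ergodic theorem for $\Z^d$-actions \cite[Chapter 6]{Kre} to the bounded function $u\mapsto\int_UD\hat u$. For almost every $u$ it gives a matrix $\Phi(u)$ such that the mean of $D\hat u$ over $nV$ tends to $\Phi(u)$ as $n\to\infty$, for every box $V$ that is rational in the basis $(v_i)$. The maps $x\mapsto\hat u(nx)/n$ are uniformly Lipschitz and vanish at $0$. They therefore converge locally uniformly to $\Phi(u)x$. Every node is joined to $\Lambda$ by a path of bounded length, so $u(x)=\Phi(u)x+o(|x|)$. Hence $\Phi(u)\in\cM$.

\emph{Step 3: Jensen's inequality.}
Fix $n$. Let $w_j(x)$ be the mean of $\hat u_j$ over $x+nU$, and let $\Phi_n(u,x)$ be the mean of $D\hat u$ over $x+nU$. Then $w_j-Fx$ is Lipschitz and $k_j$-periodic. The distribution of $Dw_j$ is that of $\Phi_n(u,x)$, when $u$ has law $\mu_j$ and $x$ is uniform in $U$.

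The function $\Phi_n$ is continuous, and it is linear in finitely many nodal values. So these distributions have bounded second moments by \eqref{eq:moment}. They converge to the corresponding distribution under $\mu$, which is supported in the ball of radius $L$. Lemma \ref{lem:zhang} gives, for every quasiconvex $f$,
\[
f(F)\le\frac1{|U|}\int\!\!\int_Uf(\Phi_n(u,x))\,dx\,d\mu(u).
\]
As $n\to\infty$, we have $\Phi_n(u,x)\to\Phi(u)$ boundedly. Therefore $f(F)\le\int f(\Phi)\,d\mu\le\max_{\overline\cM}f$.
\end{proof}

\section{Cut-out lattices that obey a prescribed local rule}\label{sec:realize}

In this section and the next, $\Lambda=\Z^d$. A \emph{state} is a pair $\sigma=(G,s)\in\R^{d\times d}\times\R^m$. The matrix $G$ will be the macroscopic gradient up to a rotation, and $s$ lists some internal variables.

\begin{definition}
A \emph{rule} is a compact semialgebraic set $\cR$ of tuples of states $(\sigma,\sigma^{(1)},\dots,\sigma^{(d)})$, such that the matrix $G$ is the same throughout each tuple. We require that $\cR$ contain a constant tuple $(\sigma^0,\dots,\sigma^0)$ with $G=I$, and we call $\sigma^0$ the \emph{reference state}. A \emph{solution} of the rule is a family $(\sigma_\alpha)_{\alpha\in\Z^d}$ with
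\[
(\sigma_\alpha,\sigma_{\alpha+e_1},\dots,\sigma_{\alpha+e_d})\in\cR\qquad\text{for all }\alpha .
\]
\end{definition}

All the states of a solution share one matrix $G$. The main goal of this section is the following result.

\begin{proposition}\label{prop:realize}
For every rule there is a cut-out lattice such that
\begin{align*}
\cM&=\{QG: Q\in SO(d),\ G\text{ is the matrix of a solution}\},\\
\Mper&=\{QG: Q\in SO(d),\ G\text{ is the matrix of a periodic solution}\}.
\end{align*}
\end{proposition}

In Section \ref{subsec:circuits} we express the rule by linear relations among rotations. In Section \ref{subsec:assembly} we impose these relations by hinging abstract panels together, and in Section \ref{subsec:embed} we give the panels shapes. Section \ref{subsec:small} treats small motions.

\subsection{Linear relations among rotations}\label{subsec:circuits}

A \emph{circuit} consists of finitely many variables $R_0=Q,R_1,\dots,R_n\in SO(d)$ and finitely many relations $\sum_jR_ja_j=0$, with constant vectors $a_j\in\R^d$. A \emph{form} is an expression $\sum_jR_jb_j$ with constant vectors $b_j$. Multiplying all the variables on the left by one rotation preserves the relations and rotates the forms. So it is enough to understand the solutions with $Q=I$.

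We call a set $S\subset(\R^d)^m$ \emph{constructible} if there are a circuit and $m$ forms such that
\begin{itemize}
\item $S$ is the set of values of the forms at the solutions with $Q=I$, and
\item near each point of $S$, such a solution can be chosen as a continuous function on $S$.
\end{itemize}
Spheres centered at $0$ are constructible, by the form $R_1b$. Constructibility is clearly preserved by the following operations, in which the $t_l$ are scalars and $b$ is a constant vector:
\begin{itemize}
\item taking products;
\item imposing an equation $\sum t_lx_l=b$;
\item adjoining a coordinate $\sum t_lx_l+b$;
\item forgetting coordinates that can be chosen as continuous functions of the others.
\end{itemize}
In particular it is preserved by intersections, translations and dilations. We represent a real number $t$ by the vector $te_1$, and a list of numbers by the list of such vectors.

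\begin{lemma}\label{lem:semialg}
Every compact semialgebraic subset of $\R^m$ is constructible. So is the set $\{(te_1,te_i):|t|\le C\}$, for any $i$ and $C$.
\end{lemma}

\begin{proof}
\emph{Circles and annuli.}
Let $\Pi$ be a two-dimensional subspace, and let $n_1,\dots,n_{d-2}$ be an orthonormal basis of $\Pi^\perp$. The unit circle of $\Pi$ is given by $|x|=1$ and $|x-n_l|=\sqrt2$ for all $l$, so it is constructible. The sum of two circles of radii $a>b$ is the annulus $\{x\in\Pi:a-b\le|x|\le a+b\}$. The summands can be chosen continuously, by keeping the first one to the left of $x$. So all such annuli are constructible.

\emph{Inversion.}
Let $a=13/5$ and $b=12/5$, so that $a^2-b^2=1$, $a-b=1/5$ and $a+b=5$. For $x\in\Pi$ with $1/4\le|x|\le4$, there are exactly two points $p,p'\in\Pi$ at distance $a$ from $0$ and distance $b$ from $x$. They depend continuously on $x$, and $|p-p'|$ is bounded below. We can therefore enforce $p\ne p'$ by requiring $p-p'$ to lie in a suitable annulus. The two points are mirror images in the line $\R x$, and $2p\cdot x=1+|x|^2$. Hence
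\[
p+p'-x=x/|x|^2 .
\]
So the graph of inversion on the annulus $1/4\le|x|\le4$ is constructible.

\emph{Segments.}
For a unit vector $n\in\Pi$, inversion maps the arc $\{|x-n/2|=1/2,\ |x|\ge1/4\}$ onto the segment $\{y\in\Pi:y\cdot n=1,\ |y|\le4\}$. It follows that every segment is constructible. If $x\in\R e_1$, $y\in\R e_i$ and $y-x\in\R(e_i-e_1)$, with $i\ne1$, then $(x,y)=(te_1,te_i)$ for some $t$. This proves the second assertion.

\emph{Polynomials.}
Inversion gives the graph of $t\mapsto1/t$ on $[1/4,4]$. For $|t|\le1/2$ we have
\[
1-t^2=\Big[\tfrac12\Big(\frac1{1-t}+\frac1{1+t}\Big)\Big]^{-1}.
\]
After scaling, this gives the graph of $t\mapsto t^2$ on any bounded interval. Polarization gives products, and hence the graph of any polynomial on any box.

\emph{Semialgebraic sets.}
By the finiteness theorem \cite[Theorem 2.7.2]{BCR}, a closed semialgebraic set has the form $S=\bigcup_i\bigcap_j\{f_{ij}\ge0\}$, with finitely many polynomials $f_{ij}$. Suppose $S$ lies in a box on which $|f_{ij}|\le C$. A point $t$ of the box belongs to $S$ if and only if there are $w_{ij}\in[0,C]$ with
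\[
\prod_i\sum_j\big(f_{ij}(t)-w_{ij}\big)^2=0 .
\]
For $t\in S$ we may make the continuous choice $w_{ij}=|f_{ij}(t)|$.
\end{proof}

Now fix a rule $\cR$. By Lemma \ref{lem:semialg}, the set $\cR$ is constructible, and it remains so when we adjoin the vectors $Ge_1,\dots,Ge_d$. Fix a circuit for it. Let $X_l$ and $X^{(i)}_l$ be the forms that represent the coordinates of $\sigma$ and $\sigma^{(i)}$, and let $Y_i$ be the form that represents $Ge_i$.

Fix also a continuous choice of solution near the reference tuple, and let $(R_j^0)$ be its value at that tuple. Replace each variable $R_j$ by $R_j(R_j^0)^{-1}$, and multiply its coefficients by $R_j^0$. After this change we have $R_j^0=I$ for all $j$.

Take one copy of this circuit for each cell $\alpha\in\Z^d$. To cell $\alpha$ we add the relations
\[
Q_\alpha e_l=Q_{\alpha+e_i}e_l,\qquad X_l^{(i)}(\alpha)=X_l(\alpha+e_i)\qquad\text{for all }i,l.
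\]
This \emph{periodic circuit} has the following properties.
\begin{enumerate}
\item[(C1)] The relations of cell $\alpha$ involve only variables of the cells $\alpha,\alpha+e_1,\dots,\alpha+e_d$. When every variable equals $I$, all relations hold and $Y_i=e_i$.
\item[(C2)] In any solution of the circuit, all the $Q_\alpha$ equal one rotation $Q$. There is a solution $(\sigma_\alpha)$ of the rule such that $X_l(\alpha)=\sigma_{\alpha,l}\,Qe_1$ and $Y_i(\alpha)=QGe_i$.
\item[(C3)] Every solution of the rule arises in this way with $Q=I$. The variables of cell $\alpha$ can be taken to be a fixed function of $(\sigma_\alpha,\dots,\sigma_{\alpha+e_d})$. This function is continuous near the reference tuple, where its value is $(I,\dots,I)$.
\end{enumerate}

\subsection{Chains, wires and crossovers}\label{subsec:assembly}

An \emph{assembly} consists of a set of panels, a set of joints, and a list of which joints belong to which panels. Each joint has a reference position in $\R^d$, with which we identify it. The panels have no shape yet. Our assemblies are periodic, with finitely many panels and joints per cell. The \emph{incidence graph} has a vertex for each panel and each joint, and an edge from each panel to each of its joints.

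A \emph{placement} gives each panel $P$ a rigid motion $g_P(x)=R_Px+t_P$, with $R_P\in SO(d)$. The motions of all panels containing a joint $y$ must agree at $y$, and we write $u(y)$ for their common value. We use four components.
\medskip

\noindent{\sc Chains.}
Let $Y$ be a form in the variables of cell $\alpha$ and its neighbors. Let $y,y'$ be points such that $y'-y$ is the sum of the coefficients of $Y$. By splitting terms, write $Y=\sum_{l=1}^nR_{j(l)}c_l$ with $0<|c_l|<1$. By adding pairs $Rc-Rc$, we can make any desired variable appear.

Choose points $q_1,\dots,q_n$. The chain has the joints
\[
y,\quad q_1,\quad q_1+c_1,\quad q_2,\quad q_2+c_2,\quad\dots,\quad q_n,\quad q_n+c_n,\quad y',
\]
with one panel between each two consecutive joints. We \emph{label} the panel from $q_l$ to $q_l+c_l$ with the variable $R_{j(l)}$, and all the other panels with $Q_\alpha$. The vectors spanned by these other panels sum to $y'-y-\sum c_l=0$. So if each panel rotates by the value of its label, then
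\begin{equation}\label{eq:chain}
u(y')-u(y)=Y .
\end{equation}

\noindent{\sc Couplers.}
Let $J=\{0,\pm\frac14e_1,\dots,\pm\frac14e_{d-1}\}$. Given a point $p$ and a vector $w\ne0$, a coupler connects two panels $P,P'$ as follows. For each $c\in J$, we give $P$ the joint $p+c$ and $P'$ the joint $p+c+w$. We also add a new panel, called a \emph{link}, that has just these two joints.

Put $\xi=g_{P'}(p+w)-g_P(p)$. The links can be placed if and only if
\[
|\xi+(R_{P'}-R_P)c|=|w|\qquad\text{for all }c\in J.
\]
Applying the parallelogram law to $0$, $c$ and $-c$ gives $(R_{P'}-R_P)c=0$. Two rotations that agree on a hyperplane are equal. So the coupler imposes exactly the conditions
\begin{equation}\label{eq:coupler}
R_{P'}=R_P,\qquad t_{P'}-t_P=\xi-R_Pw\quad\text{for some $\xi$ with }|\xi|=|w|.
\end{equation}
The rotation of each link takes $w$ to $\xi$.
\medskip

\noindent{\sc Wires.}
A wire connects $P$ to $P'$ by three couplers in series, through two new intermediate panels. Their vectors $w_1,w_2,w_3$ have a common length $\ell$ and sum to zero. By \eqref{eq:coupler}, the wire imposes $R_{P'}=R_P$ and $t_{P'}-t_P=\xi_1+\xi_2+\xi_3$, where $|\xi_i|=\ell$. In other words, it imposes exactly
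\begin{equation}\label{eq:wire}
R_{P'}=R_P,\qquad|t_{P'}-t_P|\le3\ell .
\end{equation}
Since $w_1$ and $w_2$ are not parallel, the map $(\xi_i)\mapsto\sum\xi_i$ is a submersion at $(w_i)$. So the rotations in the wire can be chosen as functions of $(R_P,t_{P'}-t_P)$ that are continuous near $(I,0)$ and equal to $I$ there.
\medskip

\noindent{\sc Crossovers.}
These are needed only when $d=2$. A crossover is a coupler with $w=e_2/2$ between two new panels $P,P'$. Let $L_\pm$ be its links for $c=\pm e_1/4$. A planar rotation is determined by the image of $w$. So the crossover imposes $R_P=R_{P'}$ and $R_{L_+}=R_{L_-}$, and these two rotations can be prescribed independently. Its incidence graph can be drawn in a disk with $P,L_+,P',L_-$ on the boundary in this cyclic order, since the third link fits inside.
\medskip

\noindent{\sc The assembly.}
For each relation of cell $\alpha$, we build a closed chain, that is, one with $y=y'$. For each $i$, we build a \emph{backbone} chain for $Y_i(\alpha)$ from $\alpha$ to $\alpha+e_i$, in which every variable of cell $\alpha$ appears as a label. Both are possible by (C1). The backbone chains share their end joints, and the other chains are disjoint. It remains to connect panels with equal labels. All choices are made periodically.

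If $d\ge3$, choose for each variable one backbone panel with that label. Connect all other panels with that label to it by wires. Polygonal arcs in general position give a periodic drawing of the incidence graph without crossings.

If $d=2$, we draw the incidence graph as we build it. The position of a joint in this drawing need not be its reference position. Draw the backbone chains along the edges of the square grid. Every variable of cell $\alpha$ labels a panel on the left side of the square $\alpha+[0,1]^2$, and also one on its bottom side. Choose one of each, and call them the \emph{masters} of the variable. Draw the closed chains of cell $\alpha$ as the boundaries of small disjoint polygons inside this square.

By (C1), every label on these closed chains, or on the left or bottom side, has a master on the boundary of the square. Join each non-master panel among these to such a master by a polygonal arc. Also join the two masters of each variable of cell $\alpha$. The arcs are to run inside the square and outside the polygons, in general position.

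Replace each crossing of two arcs by a crossover, with one arc passing through $P,P'$ and the other through $L_+,L_-$. These four panels inherit the labels of their arcs. Finally, replace each remaining piece of an arc by a wire. The incidence graph of a wire can be drawn in a thin neighborhood of that piece. So again we have a periodic drawing without crossings.

\begin{lemma}\label{lem:assembly}
The free parameters of the assembly can be chosen so that the following hold.
\begin{enumerate}[(a)]
\item Different joints have different reference positions.
\item Every placement determines a solution of the periodic circuit, and $u(\alpha)=u(0)+QG\alpha$ for $\alpha\in\Z^d$.
\item Every solution of the rule arises from a placement with $u(\alpha)=G\alpha$. If the solution is periodic, so is the placement.
\end{enumerate}
\end{lemma}

\begin{proof}
(b) The wires and crossovers force all panels with the same label to have the same rotation. We take it as the value of that variable. By \eqref{eq:chain}, the closed chains say that all the relations hold. By (C2), the backbone chains then say that $u(\alpha+e_i)-u(\alpha)=QGe_i$.

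(c) First fix the reference positions of the joints in the chains and crossovers. Given a solution of the rule, define the variables by (C3), and rotate every labeled panel by the value of its label. Put $u(\alpha)=G\alpha$. By \eqref{eq:chain}, this is consistent with a placement of the backbone. In each closed chain and each crossover of cell $\alpha$, send one chosen joint $y+\alpha$ to $y+G\alpha$. This places that component, and the chains close because the relations hold.

Every panel $P$ of cell $\alpha$ placed so far satisfies $|g_P(\alpha)-G\alpha|\le C$. Here $C$ depends neither on the solution nor on the wires. A wire joins panels of the same cell or of adjacent cells, and these panels have equal rotations. Since $G$ is bounded,
\[
|t_{P'}-t_P|=|g_{P'}(\alpha)-g_P(\alpha)|\le C'.
\]
Choose $\ell\ge C'$. Then every wire can be placed, by \eqref{eq:wire}. We place it by a fixed function of $(R_P,t_{P'}-t_P)$, chosen as after \eqref{eq:wire}. All our choices then preserve periodicity.

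(a) Apart from the points of $\Z^d$, the joints fall into clusters: the base joint of a closed chain, a pair $\{q_l,q_l+c_l\}$, or the joints of a coupler. No two joints in one cluster differ by an element of $\Z^d$, provided that $\ell$ avoids a countable set. Each cluster can be translated freely. So generic choices give (a). We make them first for the chains and crossovers, then for $\ell$, and then for the wires.
\end{proof}

\subsection{The proof of Proposition \ref{prop:realize}}\label{subsec:embed}

\begin{lemma}\label{lem:embed}
There is a periodic family of polyhedra, one for each panel of the assembly, with the following properties. Each is the closure of its interior, and this interior is connected. Each has the joints of its panel, at their reference positions, among its vertices. Two of the polyhedra meet only at their common joints.
\end{lemma}

\begin{proof}
Start with the periodic drawing of the incidence graph. We first move the joints to their reference positions.

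Suppose we want to move one orbit $p+\Z^d$ to $p'+\Z^d$, taking $p$ to $p'$ and fixing finitely many other orbits. Since $d\ge2$, there is a polygonal path from $p$ to $p'$ that avoids those orbits. Divide it into short steps. Each step is achieved by a piecewise linear homeomorphism supported in a small cube, which we repeat periodically.

In this way we move the orbits of joints one at a time, first to auxiliary positions and then to their reference positions. This is possible by Lemma \ref{lem:assembly}(a). The result is a periodic polygonal drawing without crossings, in which every joint is at its reference position.

For each panel, the arcs leading to its joints form a tree. Different trees meet only at joints, which are leaves of the trees. Put a small cube around each vertex of each polygonal tree, other than the joints. Then replace each segment of the tree by a thin double pyramid whose tips are the ends of the segment. If the cubes are small enough, and then the pyramids thin enough, the resulting polyhedra have the stated properties.
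\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Triangulate the polyhedra of Lemma \ref{lem:embed} periodically, with the joints among the vertices. Put a spring on every edge and penalize every $d$-simplex. The incidence graph is connected, so this is a cut-out lattice.

A mechanism moves each simplex by a proper rigid motion. Two simplices that share a $(d-1)$-face must have the same motion. Each polyhedron has connected interior, so its simplices are connected through such faces, and it moves rigidly. Thus the mechanisms are exactly the placements of the assembly.

By Lemma \ref{lem:assembly}(b), every mechanism satisfies $u(x)=QGx+O(1)$, where $G$ is the matrix of a solution. If the mechanism is periodic, so are the rotations of the panels, and hence so is the solution. The converse statements follow from Lemma \ref{lem:assembly}(c), after composing with a rotation.
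\end{proof}

\subsection{Small motions}\label{subsec:small}

We now let the rule depend on a parameter. Suppose the states have the form $\sigma=(G,\beta,s)$, where the vector $\beta$, like $G$, is the same throughout each tuple of $\cR$. Suppose also that $\beta=0$ in the reference state.

\begin{proposition}\label{prop:small}
For such a rule there are a cut-out lattice $\mathcal U$ and a number $\delta_0>0$ with the following property. Fix $\beta$ and $\delta\le\delta_0$. Assume that all solutions with parameter $\beta$ take values within distance $\delta$ of $\sigma^0$, and that one of them, $\bar\sigma$, is constant and has $G=I$.

Then a periodic displacement of the nodes of $\mathcal U$, whose size tends to $0$ with $\delta$, yields a cut-out lattice for which Proposition \ref{prop:realize} holds with the solutions of parameter $\beta$. Each such solution is realized by an injective mechanism with macroscopic gradient $G$. This mechanism is the identity for $\bar\sigma$, and the position of each node depends continuously on the states of finitely many cells.
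\end{proposition}

\begin{proof}
Add to the periodic circuit the relations $X_l(\alpha)=0$, where $l$ runs over the coordinates of $\beta$. They hold when all the variables equal $I$. Let $\mathcal U$ be the cut-out lattice built from this circuit.

The last panel of the closed chain for $X_l(\alpha)=0$ has label $Q_\alpha$ and ends at the base joint $y$. Reshape this panel by moving its vertex $y$ to $y-\beta_le_1$, and keep that vertex hinged to the first panel of the chain. For small $\beta$ its simplices remain nondegenerate. The chain now imposes
\[
X_l(\alpha)=\beta_l\,Q_\alpha e_1 .
\]
As in Lemma \ref{lem:assembly}(b), every placement of the reshaped panels determines a solution of the rule with parameter $\beta$.

Conversely, given such a solution, apply the construction of Lemma \ref{lem:assembly}(c). Every choice in it is continuous near the reference state, and gives the identity at the reference state. For small $\delta$ we thus obtain a placement, which defines a map $u$ on the nodes of $\mathcal U$. Each value $u(x)$ depends continuously on the states of finitely many cells. Moreover
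\[
\sup_x|G^{-1}u(x)-x|\to0\qquad\text{as }\delta\to0,
\]
uniformly over all these solutions.

A sufficiently small uniform displacement of the nodes keeps the complex $\mathcal U$ embedded. Indeed, up to translation there are only finitely many pairs of nearby simplices, and meeting exactly in a common face (possibly empty) is stable under small displacements of the vertices. Hence $u$ is injective when $\delta_0$ is small.

The solution $\bar\sigma$ gives an injective map $\bar u$ such that $\bar u(x)-x$ is $1$-periodic. Its image is a cut-out lattice whose panels are congruent to the reshaped panels. The mechanisms of this lattice are the maps $u\circ\bar u^{-1}$, where $u$ is a placement of the reshaped panels. All the assertions follow.
\end{proof}

\section{A rule that recognizes any compact set}\label{sec:rule}

Let $N=d^2$, and identify matrices with points of $\R^N$. Let $\mathcal D$ be the doubling map $x\mapsto2x\bmod1$, acting on each coordinate of $[0,1)^{N+2}$. We write points of $[0,1]^{N+2}$ as $x=(c,r,m)$, with $c\in[0,1]^N$. We think of $c$ and $r$ as the center and radius of a ball, and of $m$ as a marker.

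\subsection{Storing a closed set in finitely many numbers}

\begin{lemma}\label{lem:code}
For every closed set $S\subset[0,1]^N$ there is a point $\omega\in[0,1)^{N+2}$ whose orbit $\mathcal D^n\omega=(c_n,r_n,m_n)$, $n\ge0$, has no coordinate equal to $1/2$ and satisfies
\[
S=\{y\in[0,1]^N:\ |y-c_n|\ge r_n\text{ for all $n$ with }m_n>1/2\}.
\]
\end{lemma}

\begin{proof}
If $S$ is the whole cube, take $\omega=0$. Otherwise, cover $[0,1]^N\setminus S$ by a sequence of open balls $B(a_l,\delta_l)$, with $a_l$ in the cube, $\delta_l<1/4$ and $B(a_l,3\delta_l)\cap S=\emptyset$.

We specify the binary digits of $\omega$ in consecutive blocks. The $l$th block occupies the positions $n_l+1,\dots,n_{l+1}$, where $n_1=0$. In the first $N+1$ coordinates, it consists of leading digits of $(a_l,2\delta_l)$, followed by the digits $01$. In the last coordinate it is $10\cdots0$.

No coordinate of $\omega$ is a dyadic rational, and $m_n>1/2$ exactly when $n$ is one of the $n_l$. If the $l$th block is long enough, then $|c_{n_l}-a_l|<\delta_l/2$ and $|r_{n_l}-2\delta_l|<\delta_l/2$. Therefore
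\[
B(a_l,\delta_l)\subset B(c_{n_l},r_{n_l})\subset B(a_l,3\delta_l),
\]
which proves the lemma.
\end{proof}

\subsection{The rule}

Give each cell the variables
\[
H\in[-1,1]^N,\qquad\omega,x\in[0,1]^{N+2},\qquad h,\tau\in[0,1].
\]
Let $\widetilde H\in[0,1]^N$ have the entries $(H_{ij}+1)/2$. One prime denotes the neighbor in the direction $e_1$, and two primes denote the neighbor in the direction $e_2$.

We require that $H$ and $\omega$ agree in all neighboring cells. We also require that either $H=0$, or all three of the following conditions hold.
\begin{enumerate}
\item[(R1)] \emph{The clock:} $h'=h$ and $h''-h-\sqrt2\in\{-1,-2\}$.
\item[(R2)] \emph{The reader:} at least one of the following is true.
\begin{itemize}
\item Advance: $\tau'=\tau+h$, and every coordinate of $x'-2x$ is $0$ or $-1$.
\item Restart: $\tau+h\ge1$, $\tau'=0$ and $x'=\omega$.
\end{itemize}
\item[(R3)] \emph{The test:} with $x=(c,r,m)$, either $m\le1/2$ or $|\widetilde H-c|\ge r$.
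\end{enumerate}
These requirements define a compact semialgebraic set.

\begin{lemma}\label{lem:rule}
Let $S$ and $\omega$ be as in Lemma \ref{lem:code}, and let $H\ne0$. The requirements can be met in all cells if and only if $\widetilde H\in S$, and they can never be met periodically. One family $(h_\alpha,\tau_\alpha,x_\alpha)$ works for all $H$ with $\widetilde H\in S$.
\end{lemma}

\begin{proof}
Suppose the requirements are met. Since $H\ne0$, conditions (R1)--(R3) hold in every cell. By (R1), $h$ is constant along each row in the direction $e_1$, and it increases by $\sqrt2$ modulo $1$ from one row to the next. So the family is not periodic, and there are rows in which $h$ is positive and arbitrarily small.

Consider a row with $h>0$. The reader cannot advance forever, because $\tau\le1$. So some cell in the row has $\tau=0$ and $x=\omega$. From that cell on, the reader must advance as long as $\tau+h<1$. The orbit of $\omega$ has no coordinate equal to $1/2$, so each advance replaces $x$ by $\mathcal Dx$. Hence the row contains the value $x=\mathcal D^n\omega$ for every $n<1/h$.

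It follows that (R3) holds at every point of the orbit of $\omega$. By Lemma \ref{lem:code}, $\widetilde H\in S$.

Conversely, let $h_\alpha\in(0,1)$ be the fractional part of $\frac12+\alpha_2\sqrt2$. Let $n$ be the remainder of $\alpha_1$ modulo $\lceil1/h_\alpha\rceil$, and put
\[
\tau_\alpha=nh_\alpha,\qquad x_\alpha=\mathcal D^n\omega .
\]
Then (R1) and (R2) hold, and (R3) holds whenever $\widetilde H\in S$.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:universal}, \ref{thm:small} and \ref{thm:undecidable}}

For a number $\varepsilon\ge0$, define the state of a cell by
\begin{equation}\label{eq:state}
G=I+\varepsilon H,\qquad\beta=(\varepsilon,\varepsilon\omega),\qquad s=\varepsilon(h,\tau,x).
\end{equation}
Given $K$ and $\varepsilon>0$, let $\omega$ be the point that Lemma \ref{lem:code} provides for the set
\begin{equation}\label{eq:S}
S=\{\widetilde H: H\in[-1,1]^N,\ I+\varepsilon H\in K\}.
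\end{equation}
Recall that $I\in K$, and that the variables $h,\tau,x$ are unconstrained when $H=0$. For these values of $\varepsilon$ and $\omega$, Lemma \ref{lem:rule} therefore shows that:
\begin{itemize}
\item the matrices of solutions are exactly the elements of $K\cap(I+\varepsilon[-1,1]^N)$;
\item the only matrix of a periodic solution is $I$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Choose $\varepsilon$ so large that $K\subset I+\varepsilon[-1,1]^N$. With $\varepsilon$ and $\omega$ fixed, our requirements define a rule for the states \eqref{eq:state}. Its reference state has $H=0$ and $s=0$. Since $K$ is frame-indifferent, Proposition \ref{prop:realize} gives $\cM=K$ and $\Mper=SO(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $\cR$ be the set of all tuples of states \eqref{eq:state} that meet our requirements, with $\varepsilon\in[0,1]$ and $\omega\in[0,1]^{N+2}$ now arbitrary. It is a polynomial image of a compact semialgebraic set, so it is compact and semialgebraic. It does not depend on $K$. Take $\sigma^0=(I,0,0)$, and let $\mathcal U$ be the lattice of Proposition \ref{prop:small}.

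Given $K$ and $\varepsilon$, choose $\omega$ by \eqref{eq:S} and put $\beta=(\varepsilon,\varepsilon\omega)$. All solutions with this parameter stay within $C\varepsilon$ of $\sigma^0$, and $\bar\sigma=(I,\beta,0)$ is a constant solution. So Proposition \ref{prop:small} applies if $\varepsilon_0<1$ is small enough.

Every $F\in K$ has a polar decomposition $F=QG$, with $Q\in SO(d)$ and $G=(F^TF)^{1/2}$. Here $G\in K$ and $|G-I|\le\varepsilon$. So $G$ is the matrix of a solution, and (a) and (b) follow.

For (c), first keep $G=I$, and move $s_\alpha$ linearly from $0$ to $\varepsilon(h_\alpha,\tau_\alpha,x_\alpha)$, using the family in Lemma \ref{lem:rule}. This is a path of solutions because $H=0$. Then keep $s_\alpha$ fixed and let $G=G(t)$, where $F(t)=Q(t)G(t)$ is the polar decomposition. This too is a path of solutions. Proposition \ref{prop:small} gives a continuous family of injective mechanisms, which we compose with $Q(t)$ for $t\ge0$.
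\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
By Berger's theorem \cite{Ber}, no algorithm decides whether a finite set of Wang tiles can tile the plane. Given tiles numbered $1,\dots,n$, consider the states $(G,s)$ with $G\in\{I,\frac12I\}$ and $s\in\{1,\dots,n\}$. Require that neighboring cells have the same $G$, and that their tiles match if $G=\frac12I$. This is a rule consisting of finitely many rational points.

Consider the lattice of Proposition \ref{prop:realize}. If there is no tiling, then $\cM=SO(2)$, and Theorem \ref{thm:hull} gives $\cZ=SO(2)$. If there is a tiling, then $\frac12I\in\cM\subset\cZ$.

It remains to see that such a lattice can be computed from the tiles. The circuit of Lemma \ref{lem:semialg} is explicit and has algebraic coefficients. Tarski's decision procedure finds an algebraic solution $(R_j^0)$ over the reference tuple; continuity is not needed for Proposition \ref{prop:realize}. The drawing, the constant $C'$ and the generic choices in Lemma \ref{lem:assembly} can all be found using algebraic numbers.

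Finally, fix a combinatorial type and a bound on the coordinates. The conditions of Lemma \ref{lem:embed} on the triangulated polyhedra are then semialgebraic, with algebraic coefficients. They have a real solution for some type and bound, and hence an algebraic one. An exhaustive search finds it.
\end{proof}

\section{Deformed Kagome metamaterials}\label{sec:kagome}

We return to a familiar family of lattices, and prove Theorem \ref{thm:kagome}. In a mechanism, the triangles $T+\alpha$ and $T'+\alpha$ rotate by unit complex numbers $p_\alpha$ and $q_\alpha$. The node $\alpha+a_i$ belongs to both $T+\alpha$ and $T'+\alpha+v_i$, so
\begin{equation}\label{eq:kagome}
u(\alpha+v_i)-u(\alpha)=p_\alpha a_i+q_{\alpha+v_i}b_i,\qquad i=1,2.
\end{equation}
Conversely, every solution of \eqref{eq:kagome} with $|p_\alpha|=|q_\alpha|=1$ defines a mechanism.

Average \eqref{eq:kagome} over $\Lambda\cap kU$, and let $k\to\infty$ along a subsequence. If the mechanism has a macroscopic gradient $F$, we obtain
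\begin{equation}\label{eq:means}
F=pA+qB,
\end{equation}
where $p$ and $q$ are the limits of the means of $p_\alpha$ and $q_\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:kagome}]
(a) Since $\det(BA^{-1})>0$, we have $\lambda_1=\lambda_2$ exactly when $B$ is a complex multiple of $A$. In that case $A+B=I$ shows that both maps are conformal. By \eqref{eq:means}, $\cM$ lies in the linear space of conformal matrices. By Theorem \ref{thm:hull}, so does $\cZ$.

(b) Now $A$ and $B$ are linearly independent over $\C$, so they form a complex basis of the real-linear maps of $\C$. If $pA+qB$ annihilates a vector $e\ne0$, then $|p|\,|Ae|=|q|\,|Be|$. Every rank-one matrix therefore satisfies $\lambda_1|q|\le|p|\le\lambda_2|q|$. So the quadratic forms
\[
|p|^2-\lambda_1^2|q|^2\qquad\text{and}\qquad\lambda_2^2|q|^2-|p|^2
\]
are quasiconvex. On $\cM_1$ they equal $1-\lambda_1^2$ and $\lambda_2^2-1$. This proves the inclusion $\subset$ in \eqref{eq:lens}.

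Conversely, let $(p,q)$ satisfy the inequalities in \eqref{eq:lens}. Then $|q|\le1$, and if $|q|=1$ the matrix belongs to $\cM_1$. So assume $|q|<1$. The ratio $|Be|/|Ae|$ takes every value in $[\lambda_1,\lambda_2]$. Hence we can choose $e$ so that $w=-Be/Ae$ satisfies
\[
1-|p|^2=|w|^2(1-|q|^2).
\]
Choose a unit complex number $z$ that solves the real-linear equation $\operatorname{Re}(\bar pwz)=|w|^2\operatorname{Re}(\bar qz)$. Then
\[
|p+twz|^2-1=|w|^2\big(|q+tz|^2-1\big)\qquad\text{for all }t\in\R .
\]
The right side has one negative root and one positive root. At both roots, the matrix $(p+twz)A+(q+tz)B$ belongs to $\cM_1$. The direction $z(wA+B)$ annihilates $e$, so it has rank one. Hence $pA+qB\in\cM_1^\qc$.

The set \eqref{eq:lens} has nonempty interior, and it lies in $\cZ$ by Theorem \ref{thm:hull}.

(c) The matrix $B$ corresponds to $(p,q)=(0,1)$, which violates \eqref{eq:lens}. To show that $B\in\cZ$, we look for a mechanism with $q_\alpha\equiv1$. The equations \eqref{eq:kagome} are then compatible if and only if
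\begin{equation}\label{eq:closure}
a_2(p_{\alpha+v_1}-p_\alpha)=a_1(p_{\alpha+v_2}-p_\alpha)\qquad\text{for all }\alpha.
\end{equation}
For $\alpha=n_1v_1+n_2v_2$, try $p_\alpha=\zeta_1^{n_1}\zeta_2^{n_2}$ with $|\zeta_1|=|\zeta_2|=1$. Equation \eqref{eq:closure} becomes $a_1\zeta_2-a_2\zeta_1=c$, where $c=a_1-a_2$. This asks for a triangle with base $c$ whose other sides have lengths $|a_1|$ and $|a_2|$. There are exactly two solutions: $\zeta_1=\zeta_2=1$, and the mirror image
\begin{equation}\label{eq:zeta}
\zeta_1=\frac{\bar a_2c}{a_2\bar c},\qquad\zeta_2=\frac{\bar a_1c}{a_1\bar c}.
\end{equation}
Up to sign, the arguments of these numbers are twice the angles of $T$ at $a_2$ and at $a_1$. In particular, neither number equals $1$. Put
\[
\gamma=\frac{a_1}{\zeta_1-1}=\frac{a_2}{\zeta_2-1}.
\]
Then $u(\alpha)=B\alpha+\gamma p_\alpha$ solves \eqref{eq:kagome}. So $B\in\cM\subset\cZ$.

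Finally, suppose a periodic mechanism has gradient $B$. By \eqref{eq:means}, the mean of $p_\alpha$ is $0$ and the mean of $q_\alpha$ is $1$. Hence $q_\alpha\equiv1$, and $p_\alpha$ is a nonconstant periodic solution of the linear equation \eqref{eq:closure}. One of its nonconstant Fourier modes must also be a solution. So the numbers \eqref{eq:zeta} are roots of unity, and all the angles of $T$ are rational multiples of $\pi$.
\end{proof}

\begin{remark}
For the standard Kagome lattice we have $A=B=\frac12I$. Then \eqref{eq:means} shows that $\cM=\cM_1$ is the convex set of isotropic compressions. So Theorem \ref{thm:hull} recovers the soft set found in \cite{LKb}.

The proof of \eqref{eq:lens} uses only the form of $\cM_1$. It therefore also applies to the counter-rotating mechanisms of the planar kirigami in \cite{ZNCTP}, whenever $A$ and $B$ are invertible and $\lambda_1<\lambda_2$. In both settings it uses the full range of the mechanism, including states that interpenetrate.
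\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:zhang}}\label{app}

By rescaling, we may assume that all the $\phi_j$ are $1$-periodic. Choose $r$ so that $\nu$ is supported in the open ball of radius $r$ about $F$. Let $g_j$ equal $|D\phi_j|$ where $|D\phi_j|\ge r$, and $0$ elsewhere. The volume fraction of the set $\{|D\phi_j|\ge r\}$ tends to $0$. So $\langle g_j\rangle\to0$ by the Cauchy--Schwarz inequality.

Let $O_j$ be the periodic set on which the Hardy--Littlewood maximal function of $g_j$ exceeds $r$. By the weak-type inequality, its volume fraction tends to $0$. Outside $O_j$, the maximal function of $|D\phi_j|$ is at most $2r$. Hence $\phi_j$ is $Cr$-Lipschitz on the complement of $O_j$.

Extend each component of $\phi_j$ from this complement by the formula
\[
\tilde\phi_j(x)=\inf_{y\notin O_j}\big(\phi_j(y)+Cr|x-y|\big).
\]
The extensions are periodic and uniformly Lipschitz, and $D\tilde\phi_j=D\phi_j$ almost everywhere outside $O_j$. So the distributions of $F+D\tilde\phi_j$ are supported in a fixed ball and converge to $\nu$. By quasiconvexity,
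\[
f(F)\le\langle f(F+D\tilde\phi_j)\rangle\longrightarrow\int f\,d\nu .
\]
This proves the lemma. \qed

\end{document}
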